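# Continuum many smooth structures on every 4-manifold with a collared end

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected topological 4-manifold with a collared end has continuum many pairwise non-diffeomorphic smooth structures. This includes the interior of every compact connected 4-manifold with nonempty boundary. The same conclusion holds for $M\times\mathbb R$ for every connected 3-manifold $M$. The main tool is a version of Taubes's periodic end theorem in which the end may branch.

## 1. Introduction

It is a central open question whether every open 4-manifold has uncountably many smoothings [G3, Question 1.1]. The basic case is that of a *collared end*: an end with a closed neighbourhood homeomorphic to $M\times[0,\infty)$, where $M$ is a closed connected 3-manifold.

**Previous results.**

- Uncountably many smoothings were found by Taubes for $\mathbb R^4$ [T2] and by Gompf for punctured manifolds [G2].
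- Extensions by Ding and Fang [Fa] were combined and generalized by Gompf and Stipsicz [GS, 9.4.24–25]. They give uncountably many smoothings if $M$ has a bicollared topological embedding in some $\#_n\mathbb{CP}^2$, or if $M$ is orientable and a finite cover of it embeds smoothly there.
- For arbitrary $M$, Bižaca and Etnyre [BE] found countably infinitely many smoothings, with one case completed by Ganzell (see [G3]). They conjectured that shaving the ends of their examples produces uncountably many. Further countable families were found by Taylor [Ty], Gompf [G3] and, in 2026, Eli, Hom and Lidman [EHL].

**Conventions.** Embeddings between oriented 4-manifolds are smooth and preserve orientation unless stated otherwise. A compact set *embeds* if some neighbourhood of it does. When we count smoothings, diffeomorphisms need not preserve orientation. The lattice $E_8$ is negative definite. A *homeomorph* is an oriented smooth manifold $R$ homeomorphic to $\mathbb R^4$. We fix a homeomorphism, write $\rho$ for the radius function, and put $R_t=\{\rho<t\}$.

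**New results.** We remove every hypothesis on $M$.

**Theorem A.** *Every connected topological 4-manifold with a collared end has $2^{\aleph_0}$ pairwise non-diffeomorphic smoothings. So does $M\times\mathbb R$ for every connected 3-manifold $M$ without boundary, compact or not.*

In particular, this covers the interior of any compact connected topological 4-manifold with nonempty boundary, which need not be orientable or smoothable. Theorem A follows from a more general criterion.

**Theorem B.** *Let $\mathfrak e$ be an end of a connected topological 4-manifold $X$. Suppose an open neighbourhood $\Omega$ of $\mathfrak e$ has a smoothing and an oriented covering space, each compact subset of which embeds in a closed smooth 4-manifold with $H_1=0$ and $b^+=0$.*

*Then there are smoothings $X_t$, $t\ge1$, and an open neighbourhood $V$ of $\mathfrak e$, with induced smoothings $V_t$, such that the following holds. For $s<t$, every neighbourhood of $\mathfrak e$ in $X_t$ contains a compact set that does not embed in $V_s$ with either orientation. Each diffeomorphism type occurs for only countably many $t$. If $\Omega=X$, one can take $V=X$.*

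The method also distinguishes infinite end sums. Two homeomorphs are *compactly equivalent* if each compact subset of either one embeds in the other. Gompf [G4, §3] noted that there was "no apparent way" to distinguish the compact equivalence classes of the infinite sums $\natural_\infty R_t$.

**Theorem C.** *Let $R$ be a homeomorph whose end is diffeomorphic to the end of a one-ended, simply connected smooth 4-manifold with negative definite form containing $E_8$. There is a $t_0$ such that:*

1. *the manifolds $\natural_\infty R_t$, $t\ge t_0$, are pairwise compactly inequivalent;*
2. *for every connected 3-manifold $M$ without boundary, no three of the manifolds $(M\times\mathbb R)\natural R_t$, $t\ge t_0$, are mutually diffeomorphic.*

The homeomorphs $\mathcal R_n$ of [BE] satisfy this hypothesis. So (2) confirms the Bižaca–Etnyre conjecture for their smoothings $(M\times\mathbb R)\natural\mathcal R_n$, shaved along the summand $\mathcal R_n$. We make no claim about other shavings, and the question for arbitrary open 4-manifolds remains open.

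**The idea and its sources.** Sato and Taniguchi [ST] turn a hypothetical filling into a definite self-cobordism without nontrivial $SU(2)$ representations, iterate it, and contradict Taubes's theorem. They also follow Chern–Simons invariants through connected sums and through cobordisms with controlled fundamental group. We combine these two ideas.

A hypothetical diffeomorphism, lifted to a universal cover, gives a definite cobordism from one end to *many* copies of that end. Iterating it produces a tree, to which Taubes's theorem does not apply. We truncate the tree and close it with indefinite caps. A Chern–Simons argument along each branch forces instantons to be almost flat on the caps, and there we can cancel $b^+$.

The one-dimensional moduli space we use is that of Fintushel and Stern [FS]. Our modified equation draws on Taubes's obstruction spaces [T1] and on holonomy perturbations [Do]. The principle that simply connected cobordisms cost energy also underlies [Da, NST]. Finite covers were used in [BE, GS]. Kato [Ka] studied different tree-like ends, arising from Casson handles.

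## 2. Donaldson's theorem when $b^+$ is far away

A *neck* is a compact connected oriented smooth 4-manifold $N$ with a closed connected oriented hypersurface $Y\subset\operatorname{int}N$, such that $\pi_1Y\to\pi_1N$ is trivial.

A *cap* is a compact connected oriented smooth 4-manifold $C$ together with:

- a compact connected codimension-zero submanifold $D\subset\operatorname{int}C$ such that $\pi_1D\to\pi_1C$ is trivial;
- classes $\sigma_1,\dots,\sigma_p\in H_2(D;\mathbb Z)$ with positive definite intersection matrix.

**Theorem 2.1.** *Given a neck and a cap, there is an $n\ge1$ with the following property. No closed connected oriented smooth 4-manifold $Z$ with $H_1(Z;\mathbb Z)=0$ contains a finite family of pairwise disjoint copies of the neck and the cap such that:*

*(a) the total number of classes $\sigma_i$ in all the caps is $b^+(Z)$;*

*(b) each copy of $Y$ bounds a compact submanifold $Z_Y\subset Z$, and each cap lies in at least $n$ of the $Z_Y$;*

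*(c) $H_2(Z)$ contains a copy of $E_8$ represented by cycles that miss every neck and every $Z_Y$.*

Fix metrics on $N$ and $C$. All constants in §§2.1–2.3 depend only on these two models and the choices made on them.

### 2.1 The equation

Let $E$ be an $SO(3)$ bundle with adjoint bundle $\mathfrak g$. We use $L^6_1$ connections and $L^6_2$ gauge transformations. Recall that $L^6_1\subset C^0$ is a compact inclusion. Put
$$q(U)=-\int_U\langle F_A\wedge F_A\rangle .$$
We scale the inner product so that $q(Z)=-p_1(E)/4$ for closed $Z$. Where $A$ is anti-self-dual (ASD), $q$ is the energy $\|F_A\|_{L^2}^2$. A nonflat instanton on $S^4$ has energy at least $1$.

On the model cap, choose:

- closed 2-forms $\omega_i$, compactly supported in $\operatorname{int}D$ and Poincaré dual to the $\sigma_i$;
- a point $x\in\operatorname{int}D$;
- finitely many smooth functions $\chi_\alpha\ge0$, supported in convex balls in $D$, whose sum is $1$ on the supports of the $\omega_i$;
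- a path in $D$ from $x$ to the centre of each of these balls.

Let $P^A_{\alpha,y}$ be parallel transport along the $\alpha$-th path followed by the radial segment to $y$. For $v=(v_1,\dots,v_p)\in\mathfrak g_x^{\,p}$, define
$$\eta(A,v)(y)=\sum_{i,\alpha}\chi_\alpha(y)\,\omega_i(y)\otimes P^A_{\alpha,y}v_i .$$
This is gauge equivariant and satisfies $|\eta|\le c|v|$. The power series for parallel transport shows that $\eta\in C^0$ depends smoothly on $v$ and on $A\in C^0$. We study pairs $(A,v)$ satisfying
$$\big(F_A-\eta(A,v)\big)^+=0. \tag{1}$$

For a solution, write $G=F_A-\eta$ and
$$\mathcal E_C=\|F_A\|^2_{L^2(C)}+|v|^2 .$$
Since $G$ is ASD, expanding $\langle G\wedge G\rangle$ gives
$$q(C)=\|G\|^2_{L^2(C)}+\int_C\langle\eta\wedge\eta\rangle-2\int_C\langle F_A\wedge\eta\rangle . \tag{2}$$
The form $Q(v)=\sum_{i,j}(\sigma_i\cdot\sigma_j)\langle v_i,v_j\rangle$ is positive definite. Since $F_A=G+\eta$, there is a constant $c_0$ with
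$$\mathcal E_C\le c_0\big(\|G\|^2_{L^2(C)}+Q(v)\big). \tag{3}$$

### 2.2 The cap estimate

**Lemma 2.2.** *There is an $\varepsilon>0$ such that every solution of (1) on $C$ with $\mathcal E_C\le\varepsilon$ satisfies*
$$\mathcal E_C\le 2c_0\,q(C). \tag{4}$$
*The curvatures of these solutions are uniformly bounded in $L^6(D)$.*

*Proof.* Put $\delta=\mathcal E_C^{1/2}$. Equation (1) gives $\|F_A^+\|_{L^\infty}=O(\delta)$.

Let $C'$ be $C$ minus a thin open collar, and let $D'$ be a thin collar enlargement of $D$. Then $\pi_1D'\to\pi_1C'$ is trivial. Cover $C'$ by finitely many small convex balls, so that those meeting $D$ lie in $D'$.

*Local frames.* On a slight enlargement of each ball, Uhlenbeck's gauge fixing theorem [U] gives a connection form $a\in L^3_1$ with $d^*a=0$ and $\|a\|_{L^2_1}=O(\delta)$. We have $d^+a=F_A^+-(a\wedge a)^+$. For a cutoff function $\chi$, the elliptic estimate gives
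$$\|\chi a\|_{L^3_1}\le c\big(\delta+\|a\|_{L^4}\|\chi a\|_{L^{12}}\big).$$
Since $L^3_1\subset L^{12}$, the last term can be absorbed when $\delta$ is small. Then $a\wedge a$ is $O(\delta^2)$ in $L^6$ on a smaller ball. A second elliptic estimate gives $\|a\|_{L^6_1}=O(\delta)$ on the original ball. This proves the curvature bound, and shows that $|a|=O(\delta)$ pointwise.

*A frame over $D$.* Any fixed loop in $D'$ is null-homotopic in $C'$. Subdivide a null-homotopy into squares, each lying in one of the balls. The holonomy of the loop is then a product of a fixed number of conjugates of elements $1+O(\delta)$, so it is $1+O(\delta)$.

For each ball meeting $D$, rotate its frame by a constant. Do this so that at the centre it equals the parallel transport of one chosen frame at $x$, along a fixed path in $D'$. By the holonomy estimate, these frames differ by $O(\delta)$ on overlaps. Their covariant derivatives are also $O(\delta)$. Average them with a partition of unity and apply Gram–Schmidt. The result is a frame over $D$ whose connection form satisfies $|a|=O(\delta)$.

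*The inequality.* In this frame $\eta=\sum_i\omega_i\otimes v_i+O(\delta^2)$, with the $v_i$ constant. Hence
$$\int\langle\eta\wedge\eta\rangle=Q(v)+O(\delta^3).$$
By Stokes's theorem, $\int\langle da\wedge(\omega_i\otimes v_i)\rangle=0$. Since $F_A=da+a\wedge a$, it follows that
$$\int\langle F_A\wedge\eta\rangle=O(\delta^3).$$
Now (2) and (3) give $q(C)\ge\delta^2/c_0-O(\delta^3)$, which proves (4) for small $\delta$. ∎

Decrease $\varepsilon$ so that $\varepsilon<1/4$ and so that the following holds. If $A$ preserves a splitting $E=\mathbb R\oplus L'$ and $\|F_A\|^2_{L^2(C)}\le\varepsilon$, then
$$\langle c_1(L'),\sigma_i\rangle=0\quad\text{for all }i. \tag{5}$$
This is possible because these numbers are integers bounded by $c\|F_A\|_{L^2(C)}$.

### 2.3 The neck estimate

Put $\beta=\min\{1/4,\ \varepsilon/(4c_0)\}$.

**Lemma 2.3.** *There is a $\tau>0$ such that every ASD $SU(2)$ connection on $N$ with energy at most $\tau$ has Chern–Simons invariant on $Y$ within $\beta$ of $0\in\mathbb R/\mathbb Z$.*

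*Proof.* Otherwise there is a sequence of counterexamples with energy tending to zero. By Uhlenbeck compactness [DK, §4.4], a subsequence converges modulo gauge, smoothly on compact subsets of $\operatorname{int}N$, to a flat connection. Its restriction to $Y$ is trivial, because $\pi_1Y\to\pi_1N$ is trivial. So the Chern–Simons invariants tend to $0$, a contradiction. ∎

### 2.4 Proof of Theorem 2.1

Choose $n\ge1/(2\tau)$ and suppose that $Z$ exists. Extend the model metrics over $Z$, and identify $H_2(Z)$ with $H^2(Z)$.

Choose $e\in E_8$ with $e^2=-2$. Let $c_1(L)=e$ and $E=\mathbb R\oplus L$. Then $p_1(E)=-2$, so $q(Z)=1/2$. By (c), $E$ is trivial over the union of all the necks and all the $Z_Y$.

Consider (1) on $Z$, with $\eta$ summed over the caps. By (a), the variable $v$ ranges over a space of dimension $3b^+(Z)$. Let $\mathcal M$ be the space of gauge equivalence classes of solutions with $\mathcal E_C\le\varepsilon$ on every cap.

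**Step 1. A solution satisfying (4) on every cap has $\mathcal E_C\le\varepsilon/2$ on every cap.**

Each cap contributes a nonnegative amount to $q(Z)=1/2$, and off the caps the integrand is $|F_A|^2$. Fix a cap $C$. Among the $n$ disjoint necks supplied by (b), one has energy at most $1/(2n)\le\tau$. Every cap lies either inside or outside the corresponding $Z_Y$. Therefore
$$0\le q(C)\le q(Z_Y)\le 1/2 .$$
Lift $A$ to an $SU(2)$ connection over $Z_Y\cup N$. Modulo $\mathbb Z$ and up to sign, $q(Z_Y)$ is its Chern–Simons invariant on $Y$. Lemma 2.3 forces $q(Z_Y)\le\beta$. Thus $\mathcal E_C\le2c_0\beta\le\varepsilon/2$.

Together with Lemma 2.2, this shows that $\mathcal M$ is both open and closed in the moduli space of all solutions.

**Step 2. $\mathcal M$ is compact.**

Take a sequence $(A_k,v_k)$ in $\mathcal M$. The $v_k$ are bounded, and the curvatures are bounded in $L^6$ on each copy of $D$.

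Any point outside these copies has a neighbourhood on which the $A_k$ are ASD and which meets at most one cap. The energy there is at most $1/2+\varepsilon<1$, so no bubble can form. Hence the curvatures are bounded in $L^6(Z)$.

Apply weak Uhlenbeck compactness and the local slice theorem [U, W]. After passing to a subsequence and changing gauge, we have $v_k\to v$ and $A_k=A+a_k$, where $d_A^*a_k=0$ and $a_k\to0$ weakly in $L^6_1$. In particular $a_k\to0$ in $C^0$. The right side of
$$d_A^+a_k=\eta(A_k,v_k)^+-F_A^+-(a_k\wedge a_k)^+$$
therefore converges in $L^6$. The elliptic estimate gives strong convergence in $L^6_1$.

**Step 3. Exactly one point of $\mathcal M$ has nontrivial stabilizer.**

A nontrivial element of the stabilizer of $(A,v)$ is a parallel rotation. Its axis is a real line bundle, which is trivial because $H^1(Z;\mathbb Z/2)=0$. So $A$ preserves a splitting $E=\mathbb R\oplus L'$. If $u$ is the corresponding parallel unit section of $\mathfrak g$, then $F_A=fu$ and $v_i=\lambda_iu$. Here the index $i$ runs over the classes of all the caps. Since $p_1(E)\ne0$, the connection is not flat, and the stabilizer is $SO(2)$.

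For such a pair, $\eta=\sum\lambda_i\omega_i\,u$ exactly. Equation (1) says that $f-\sum\lambda_i\omega_i$ is an ASD harmonic form. By (a), the $\sigma_i$ are a basis of a maximal positive subspace of $H^2(Z;\mathbb R)$. This subspace is complementary to the ASD harmonic forms. As $b_1(Z)=0$, each splitting carries exactly one solution of this kind, up to gauge.

For $L'=L$ we have $e\cdot\sigma_i=0$, so (2) becomes $q(C)=\|G\|^2_{L^2(C)}+Q(v)$ on each cap. Hence (4) holds without any smallness assumption. By Step 1, this solution lies in $\mathcal M$.

Conversely, suppose that the solution for $L'$ lies in $\mathcal M$, and put $e'=c_1(L')$. Then $e'^2=-2$ and $e'\equiv e \pmod 2$. Write $e'=e_1+e_2$ in $H_2(Z)=E_8\oplus E_8^\perp$.

By (5) and (c), $e_2$ is orthogonal to all the $\sigma_i$. So $e_2^2<0$ unless $e_2=0$. Also $e_1\equiv e\pmod{2E_8}$, so $e_1\neq0$ and $e_1^2\le-2$. It follows that $e_2=0$ and $e_1^2=-2$. The vectors $(e\pm e_1)/2$ lie in the even lattice $E_8$, and their squares sum to $-2$. One of them must vanish, so $e'=\pm e$. The two signs give the same gauge orbit.

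**Step 4. The contradiction.**

The derivative of $\eta$ is a compact operator. By the usual index formula, the expected dimension of $\mathcal M$ is therefore
$$-2p_1(E)-3(1+b^+)+3b^+=1 .$$

On a slice at the reducible point, the linearized equation is $SO(2)$-equivariant and has real index $2$. Its invariant part is the map $(a,\lambda)\mapsto d^+a-\sum\lambda_i\omega_i^+$, with $a$ a coclosed real 1-form. This is an isomorphism, as in Step 3. The remaining part is complex linear of complex index $1$.

Add a small finite-rank complex linear map, multiplied by an invariant cutoff function on the slice, to make this linearization surjective. The perturbation vanishes on reducible pairs. A neighbourhood of the reducible point in the perturbed moduli space is then $\mathbb C/SO(2)=[0,\infty)$.

Next choose finitely many sections, supported in slices away from the reducible pairs, that span the cokernels at the remaining solutions. Add a small generic linear combination of them. Smooth cutoff functions exist because the sixth power of the $L^6_1$ norm is smooth.

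At each of these two stages, the equation with its finitely many parameters is Fredholm near the compact solution set, so its zero set is locally compact. Thus, for small parameters, the solutions in a fixed isolating neighbourhood still form a compact set. We obtain a compact 1-manifold with exactly one boundary point, which is impossible. ∎

## 3. A branching version of Taubes's theorem

A *block* is a connected oriented smooth 4-manifold $W$ such that:

- $W$ has finitely many ends, possibly none, each diffeomorphic to the end of a homeomorph by an orientation-preserving map;
- the closed topological manifold $\widehat W$, obtained by adding a point at each end, has $H_1=0$ and $b^+=0$.

The block is *over $R'$* if the homeomorphs in the first condition can be chosen to embed in $R'$. It is an *$E_8$-block* if its form contains $E_8$. A homeomorph is a block over itself. A connected sum of blocks over $R'$ is a block over $R'$.

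We will use the following observation several times. A smooth manifold homeomorphic to $S^3\times\mathbb R$ contains a smooth closed connected hypersurface separating its ends. Indeed, take a homologically nontrivial component of a regular level of a smooth function tending to $\pm\infty$ at the two ends.

**Theorem 3.1.** *Let $R'\subset R$ be homeomorphs, with $R'$ relatively compact in $R$. If there is an $E_8$-block over $R'$, then $R$ does not embed in any block over $R'$.*

*Proof.* We first describe a gluing operation. Suppose an end of a block $B$ is identified with the end of a homeomorph $S$, and $S$ is embedded in a smooth manifold $W$. Take a topological round ball $K\subset S$ so large that the identification is defined near $S-\operatorname{int}K$. Delete $S-K$ from $B$ and glue in $W-\operatorname{int}K$.

The smooth structures agree near $\partial K$, so the result is smooth. It contains $B$ as an open subset. Topologically, we have filled in the end of $B$ and taken a connected sum with $W$. We call this *grafting*.

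Choose $s$ with $R'\subset R_s$. In the simply connected shell $\{s<\rho<s+1\}$, choose a connected hypersurface $Y$ separating the ends. Its fundamental group is finitely generated, so it dies in a compact connected submanifold $N$ of the shell. This is our model neck.

The ball $\{\rho\le s+1\}$ embeds in a closed simply connected smooth manifold $P$. To see this, double a compact smooth submanifold containing it, and surger loops in the complement of the ball. The open set $P-\{\rho\le s\}$ is simply connected and carries $H_2(P)$. It therefore contains a cap with $b^+(P)$ classes. This is our model cap. Let $n$ be given by Theorem 2.1.

Now suppose that $R$ embeds in a block $W$ over $R'$, and let $B_0$ be an $E_8$-block over $R'$. Define $B_k$ by grafting a copy of $W$ onto every end of $B_{k-1}$, using the embeddings
$$S\hookrightarrow R'\subset R\hookrightarrow W .$$
Each $B_k$ is a block over $R'$. Finally, graft a copy of $P$ onto every end of $B_n$, using $R'\subset P$.

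The result is a closed smooth manifold $Z$. Topologically it is a connected sum of $\widehat B_0$, copies of $\widehat W$, and copies of $P$. Hence $H_1(Z)=0$, and the caps in the copies of $P$ satisfy (a).

Each copy of $W$ added at stage $k$ contains a copy of the neck, lying in $B_k-B_{k-1}$. The caps lie in $Z-B_n$. So all the necks and caps are disjoint.

Each copy of $Y$ separates $Z$. Let $Z_Y$ be the side not containing $B_0$. A cap lies in $Z_Y$ for each of the $n$ copies of $W$ between it and $B_0$, which gives (b). The $E_8$ in $B_0$ gives (c). This contradicts Theorem 2.1. ∎

### End sums

We recall some standard facts [G1; GS, §9.4]. A *half-space* in a smooth 4-manifold $V$ is a closed tubular neighbourhood $\nu\cong\mathbb R^4_+$ of a proper ray. The complement $V-\nu$ is diffeomorphic to $V$, by a map that is the identity away from a neighbourhood of $\nu$.

For a homeomorph $S$, let $S^\circ$ be $S$ minus the interior of a half-space. It is homeomorphic to $\mathbb R^4_+$. The end sum $V\natural S$ is obtained by replacing $\nu$ with $S^\circ$. We regard it as a smoothing of $V$ that is unchanged outside $\nu$. The same applies to a locally finite family of disjoint half-spaces.

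**Lemma 3.2.** *Let $V'$ be an end sum of a connected oriented $V$ with homeomorphs $S_1,S_2,\dots$. Every compact subset of $V'$ embeds in $U\#S_1\#\cdots\#S_k$, for some $k$ and some relatively compact connected open $U\subset V$.*

*Proof.* The compact set meets only finitely many of the $S_i^\circ$. It meets each gluing hyperplane $\mathbb R^3$ within an open disc $\Delta_i$. In each of the two half-spaces removed to form that end sum, take the same smooth 4-ball, with $\Delta_i$ in its boundary. The connected sum along these balls contains $(V-\nu_i)\cup\Delta_i\cup\operatorname{int}S_i^\circ$ as an open subset. Do this for all the relevant $i$ at once, and take $U$ large. ∎

For a homeomorph $R$, let $T_t=R_t\natural\overline{R_t}$, formed as the double of $R_t^\circ$. It has an orientation-reversing involution.

**Corollary 3.3.** *Suppose there is an $E_8$-block over $R_s$, and let $t>s$. Then some compact subset of $T_t$ does not embed in any connected sum of blocks over $R_s$ and copies of $\overline{R_s}$.*

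*Proof.* The homeomorph $T_t$ contains relatively compact copies of $R_s$ and $\overline{R_s}$. Choose an open round ball $R'\subset T_t$ containing both, and a larger one $R''$. Every connected sum in the statement is a block over $R'$. By Theorem 3.1, the closure of $R''$ embeds in none of them. ∎

## 4. Two embedding lemmas

Call a homeomorph *bounded* if it embeds with compact closure in some homeomorph. By taking end sums, we see that any finite collection of bounded homeomorphs embeds in a single bounded one.

We use the following classical result of Casson and Freedman [Ca, Fr]; see also [BE] and [GS, §9.4].

> Let $U$ be a simply connected oriented smooth 4-manifold, not necessarily compact, and suppose $H_2(U)$ contains an orthogonal sum of $k$ hyperbolic planes. Then this sublattice is carried by an open subset $U_0\subset U$ that is homeopmorphic to $\#_k(S^2\times S^2)-\mathrm{pt}$ and embeds smoothly in $\#_k(S^2\times S^2)$.

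Here $U_0$ is the interior of a 4-ball with Casson handles attached along $k$ zero-framed Hopf links.

Let $K\subset U_0$ be the complement of an open topological collar of its end. Then $S=\#_k(S^2\times S^2)-K$ is contractible, and its end is collared by $S^3$. By [Fr], it is a homeomorph. Shrinking $K$ slightly shows that $S$ is bounded. The new end of $U-K$ is the end of $S$, and filling in that end removes the summand $\#_k(S^2\times S^2)$ from $U$ topologically. We call this *deleting the hyperbolic summand*.

**Lemma 4.1.**

1. *There is an $E_8$-block over a bounded homeomorph.*
2. *Every compact subset of an oriented smooth manifold homeomorphic to $S^3\times\mathbb R$ embeds in a block over a bounded homeomorph.*

*Proof.* For (1), delete the three hyperbolic planes from a K3 surface.

For (2), we may take the compact set to be $S^3\times[-a,a]$. Cut along connected smooth hypersurfaces separating the ends, one on each side of this set. Close up the region between them with two compact oriented 4-manifolds.

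The complement of $S^3\times[-a,a]$ now has two components $U_\pm$, each homeomorphic to a punctured closed manifold. Surger loops to make both simply connected. Then add copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}^2}$ until both forms are odd, indefinite and of negative signature. Each form is now a sum of hyperbolic planes and copies of $\langle-1\rangle$. Delete the hyperbolic summand in each of $U_\pm$. ∎

The proof of the next lemma follows an idea of McMillan [Mc].

**Lemma 4.2.** *If $\widetilde M$ is a simply connected 3-manifold without boundary, then every compact subset of $\widetilde M\times\mathbb R$ embeds in $S^4$.*

*Proof.* We work in the PL category in dimension three. Fix a compact set $K\subset\widetilde M$. Consider pairs $(G,\Gamma)$, where $G$ is a compact codimension-zero submanifold and $\Gamma$ is a finite graph, such that $K$ can be ambiently isotoped into a regular neighbourhood of $G\cup\Gamma$. Such pairs exist: take $G\supset K$.

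If $\partial G$ has a component of positive genus, the loop theorem gives a compressing disc for $\partial G$. If the disc lies outside $G$, add the corresponding 2-handle to $G$, in general position with respect to $\Gamma$. If it lies inside, write $G=G'\cup(\text{1-handle})$. Then $G\cup\Gamma$ collapses onto $G'\cup\Gamma'$, where $\Gamma'$ consists of the part of $\Gamma$ outside $G$ and a tree in the handle.

In either case we get a new pair, and the sum of the squares of the genera of the boundary components decreases. So we may assume that $\partial G$ consists of spheres.

Each component of $G$ is then simply connected, by van Kampen's theorem. By the Poincaré conjecture, proved by Perelman, it is $S^3$ with some balls removed. Thus either $\widetilde M=S^3$, or $K$ embeds in a connected orientable manifold made from punctured 3-spheres and 1-handles. The double of such a manifold is $\#_r(S^1\times S^2)$ for some $r\geq0$. This embeds smoothly in $S^4$ with a product neighbourhood. ∎

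## 5. Proofs of the main theorems

Call a connected smooth 4-manifold *admissible* if it has an oriented covering space whose compact subsets all embed in blocks over one fixed bounded homeomorph.

### Proof of Theorem B

**Step 1. $X$ has a smoothing in which an open neighbourhood $V$ of $\mathfrak e$ is admissible.**

If $\Omega=X$, take $V=X$. Otherwise choose a neighbourhood $J\subset\Omega$ of $\mathfrak e$ that is a connected smooth submanifold, is closed in $X$, and has compact boundary. The manifold $X-\operatorname{int}J$ has finitely many components.

By Quinn's theorem [FQ, §8.2], a connected topological 4-manifold has a smoothing in the complement of an interior point, extending a given smoothing of its boundary. So the smoothing of $J$ extends over $X-\{p_1,\dots,p_m\}$ for finitely many points $p_i\notin J$.

In disjoint topological charts in $X-J$, choose compact neighbourhoods $L_i$ of the $p_i$ with smooth connected boundaries. Join each $L_i$ to $J$ by a smooth 1-handle, and call the union $H$.

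Choose a half-space $\nu\subset\operatorname{int}J$ running to $\mathfrak e$. Since $\operatorname{int}H$ is connected, there is a homeomorphism $h$ of $X$, compactly supported in $\operatorname{int}H$, such that $h(\operatorname{int}\nu)$ contains all the $p_i$. The open set $X-h(\nu)$ is smooth and is homeomorphic to $X$. Use it as the smoothing of $X$. Then $V=\operatorname{int}H-h(\nu)$ is a connected neighbourhood of $\mathfrak e$. It misses small closed topological balls $K_i\subset \operatorname{int}L_i$ centred at the $p_i$.

By Lemma 4.1(2), the finitely many compact sets $L_i-\operatorname{int}K_i$, with either orientation, embed in blocks over a single bounded homeomorph $R^*$.

Let $\widetilde J$ be a component of the given cover over $J$, and pull it back by the retraction $H\to J$. A compact subset of the preimage of $V$ lies in a boundary sum of a compact connected submanifold of $\widetilde J$ with finitely many copies of the $L_i-\operatorname{int}K_i$. The first piece embeds in a closed block by hypothesis, and the others embed in blocks over $R^*$.

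The boundary sum embeds in the connected sum of these blocks: form the connected sums just outside the feet of the 1-handles. Hence $V$ is admissible.

**Step 2. The smoothings.**

Let $\widetilde V$ be a connected cover and $R^*$ a bounded homeomorph witnessing admissibility. By Lemma 4.1(1), we can choose a homeomorph $R$, and scale its radius function, so that $R^*$ embeds in $R_1$ and there is an $E_8$-block over $R_1$.

Choose a half-space of $X$ that lies in $V$ and runs to $\mathfrak e$. Inside it choose an infinite, locally finite family of disjoint half-spaces. For $t\ge1$, define $X_t$ by end-summing a copy of $T_t=R_t\natural\overline{R_t}$ along each of them. Every neighbourhood of $\mathfrak e$ contains all but finitely many of these half-spaces. So every neighbourhood of $\mathfrak e$ in $X_t$ contains a copy of $T_t$.

**Step 3. The obstruction.**

Let $1\le s<t$, and let $K\subset T_t$ be the compact set from Corollary 3.3. Choose a closed topological ball $K'\subset T_t$ whose interior contains both $K$ and its image under the orientation-reversing involution.

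Suppose that $K'$ embeds in $V_s$, with either orientation. The cover $\widetilde V$ determines a cover $\widetilde V_s$ of $V_s$, which is an end sum of $\widetilde V$ with copies of $T_s$. Since $\operatorname{int}K'$ is simply connected, its embedding lifts to $\widetilde V_s$. Composing with the involution if necessary, we obtain an orientation-preserving embedding of $K$ in $\widetilde V_s$.

Apply Lemma 3.2, first to $\widetilde V_s$ and then to each summand $T_s$. By admissibility, $K$ embeds in a connected sum of a block over $R^*$ with copies of $R_s$ and $\overline{R_s}$. This contradicts the choice of $K$. So $K'$ does not embed in $V_s$.

**Step 4. Counting.**

Fix a smooth manifold $X^*$. It has a countable family of open sets that includes a neighbourhood basis of every end: take the components of the complements of a compact exhaustion.

For each $t$ admitting a diffeomorphism $\phi_t:X_t\to X^*$, choose a member $O_t\subset\phi_t(V_t)$ of this family that is a neighbourhood of $\phi_t(\mathfrak e)$. If $O_s=O_t$ with $s<t$, then a neighbourhood of $\mathfrak e$ in $X_t$ embeds in $V_s$. This contradicts Steps 2 and 3. So only countably many $t$ have $X_t\cong X^*$. ∎

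### Proof of Theorem A

For a collared end, take $\Omega=M\times(0,\infty)$. For $X=M\times\mathbb R$, take $\Omega=X$. In both cases use the product smoothing and the universal cover. Lemma 4.2 verifies the hypothesis of Theorem B. The map from $[1,\infty)$ to diffeomorphism types has countable fibres, so its image has cardinality $2^{\aleph_0}$. ∎

### Proof of Theorem C

Truncating the end of the given definite manifold produces an $E_8$-block over $R_{t_0}$ for large $t_0$. Let $t_0\le s<u<t$. By Theorem 3.1, $R_u$ does not embed in any finite connected sum of copies of $R_s$.

(1) By Lemma 3.2, the closure of $R_u$ does not embed in $\natural_\infty R_s$. It does embed in $\natural_\infty R_t$.

(2) Suppose first that $M$ is oriented. Among three mutually diffeomorphic members of the family, two are diffeomorphic preserving orientation, say those with parameters $s<t$. Then $R_t$ embeds in $(M\times\mathbb R)\natural R_s$, and the embedding lifts to the universal cover. By Lemmas 3.2 and 4.2, $R_u$ embeds in a connected sum of copies of $R_s$, a contradiction.

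Now suppose that $M$ is nonorientable and that the members with parameters $s<t$ are diffeomorphic. The universal cover has an orientation-reversing deck transformation. The same argument then embeds both $R_u$ and $\overline{R_u}$ in connected sums of copies of $R_s$ and $\overline{R_s}$. By Lemma 3.2, every compact subset of $T_u$ embeds in such a sum. This contradicts Corollary 3.3. ∎

### Remarks

1. Theorem B also applies to ends that are not collared. For example, it gives continuum many smoothings on every connected noncompact open subset of a complete nonpositively curved 4-manifold, and on every connected open subset of $M\times\mathbb R$.

2. Suppose the product smoothing of a collar extends over $X$. Then Lemma 4.2 can also be combined with Gompf's results on small exotic $\mathbb R^4$'s [G4, §3], giving a second route to uncountability. That route does not distinguish smoothings by their compact subsets. It also does not apply as it stands to the interior of a nonsmoothable compact manifold with connected boundary, or to Theorem C.
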